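\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\av}[1]{\langle #1\rangle}

\title[The critical rate in Furstenberg's theorem]{The critical rate for full dimension in Furstenberg's $\times a,\times b$ theorem}
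\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ run through the integers $a^ub^v$, where $a$ and $b$ are multiplicatively independent. We prove that for arbitrary shifts $\gamma_q$ the set of $x$ with $\liminf(\log q)\|qx-\gamma_q\|>0$ has Hausdorff dimension one. For coprime $a$ and $b$ we also show that $\log q$ is the exact threshold: for any slower rate the dimension is at most $3/4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $a,b\ge2$ be multiplicatively independent integers and let $\Sigma=\{a^ub^v:u,v\ge0\}$. Furstenberg~\cite{F} proved that $\{qx:q\in\Sigma\}$ is dense modulo one for every irrational $x$. The first effective version is due to Bourgain, Lindenstrauss, Michel and Venkatesh~\cite{BLMV}, who showed that the orbit of a Diophantine number approaches every point at the rate of a negative power of $\log\log\log q$. See~\cite{GM} for an explicit exponent and an overview of the subject.

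The complementary problem is to decide how far from a given target an orbit can stay. Using the method of Peres and Schlag~\cite{PS}, Moshchevitin~\cite{M07} proved that
\begin{equation}\label{e.old}
\liminf_{q\in\Sigma}\ \log q\,\log\log q\;\|qx\|>0
\end{equation}
on a set of full Hausdorff dimension. The same holds with $\|qx-\gamma_q\|$ in place of $\|qx\|$, for arbitrary shifts $\gamma_q$, see~\cite[Section 2]{GM}. Badziahin and Harrap~\cite{BH} obtained a Cantor-winning set for the rate $(\log q)^{1+\varepsilon}$, and noted that the Cantor sets of Badziahin and Velani~\cite{BV} also lead to~\eqref{e.old}. The question of the correct order is raised in Moshchevitin's list of open problems~\cite[Section 1.5]{M12}. He expected that~\eqref{e.old} can be improved, and suggested that it might be optimal when arbitrary shifts are allowed.

In this paper we determine the order at which full dimension is lost. It is $\log q$, with or without shifts. A dyadic range of size $q$ contains about $\log q$ elements of $\Sigma$, so targets of size $1/\log q$ remove a fixed proportion of the circle at each scale. The extra factor $\log\log q$ in~\eqref{e.old} is the number of scales after which such a target becomes independent of the past, and the earlier constructions pay for all of these scales at once.

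To avoid this loss we show that the points removed at one scale can be sorted into groups of geometrically decreasing density, each of which has as few clusters as a random set. The sorting fails only if a large number of phases $gx$, $g\in\Sigma$, take special values simultaneously. The main estimate says that this is very unlikely for \emph{every} measure that splits its mass fairly evenly at all scales. It therefore applies to the measure on our Cantor set, although that measure is singular. The converse rests on an estimate for the mutual information between the $a$-adic and the $b$-adic digits.

\section{Statement of results}\label{s.2}

Throughout, $a,b\ge2$ are multiplicatively independent integers, $\TT=\RR/\ZZ$ is identified with $[0,1)$, and $\|\cdot\|$ is the distance to the nearest integer. We write $|E|$ for the Lebesgue measure of $E$ and $\dim E$ for its Hausdorff dimension.

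\begin{definition}
For a non-decreasing function $g:\NN\to[0,\infty)$ and real numbers $\gamma=(\gamma_q)_{q\in\Sigma}$, let
$$
\Bad(g,\gamma)=\Big\{x\in\TT:\ \liminf_{q\in\Sigma,\ q\to\infty}g(q)\,\|qx-\gamma_q\|>0\Big\}.
$$
\end{definition}

\subsection{Avoiding targets at the logarithmic rate}

\begin{main}\label{m.A}
For every $\gamma$ and every non-empty open interval $I\subset\TT$,
$$
\dim\big(\Bad(\log,\gamma)\cap I\big)=1.
$$
\end{main}

\subsection{Larger targets and the exact threshold}
If the targets are a large multiple of $1/\log q$, then they are avoided only on a polynomially small set.

\begin{main}\label{m.B}
Assume that $a$ and $b$ are coprime, and let $0<\beta<1/4$. There is $C>0$ such that for all sufficiently large $N$ and all arcs $I_q\subset\TT$ of length at least $C/\log N$,
$$
\big|\{x\in\TT:\ qx\notin I_q\text{ for all }q\in\Sigma,\ q\le N\}\big|\le N^{-\beta}.
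$$
\end{main}

Together the two theorems characterize the rates that give full dimension.

\begin{maincor}\label{m.C}
Assume that $a$ and $b$ are coprime. For every $g$ and $\gamma$:
\begin{enumerate}
\item if $\liminf_{N\to\infty}g(N)/\log N>0$, then $\dim\Bad(g,\gamma)=1$;
\item otherwise $\dim\Bad(g,\gamma)\le3/4$.
\end{enumerate}
\end{maincor}

\subsection{Density of the orbit of a large set}
It follows from the effective Rudolph--Johnson theorem of~\cite{BLMV} that the orbit up to height $N$ of a set of $N^\rho$ well separated points is $O((\log N)^{-\kappa})$-dense, for a small $\kappa>0$ depending on $\rho$. For $\rho>3/4$ we obtain the optimal order.

\begin{maincor}\label{m.D}
Assume that $a$ and $b$ are coprime, and let $3/4<\rho<1$. There are $c,C>0$ such that the following holds for all large $N$.
\begin{enumerate}
\item If $X\subset\TT$ is $1/N$-separated and $\#X\ge N^\rho$, then the set $\{qx:x\in X,\ q\in\Sigma,\ q\le N\}$ meets every arc of length $C/\log N$.
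\item For some such $X$, this set misses an arc of length $c/\log N$.
\end{enumerate}
\end{maincor}

\begin{remark}
We do not claim that the number $3/4$ is sharp, and we do not know whether the dimension in Corollary~\ref{m.C}(2) is zero. Semigroups with three or more independent generators are not treated here.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{s.3} collects classical facts and a Cantor set construction. In Section~\ref{s.4} we arrange the points to be avoided into families of periodic sets. Section~\ref{s.5} contains the estimate for evenly split measures. Section~\ref{s.6} describes the sorting and proves Theorem~\ref{m.A}. Theorem~\ref{m.B} and the corollaries are proved in Section~\ref{s.7}, and Section~\ref{s.8} gives two examples.

\section{Preliminaries}\label{s.3}

We write $e(x)=e^{2\pi ix}$. Until the end of Section~\ref{s.6}, implied constants depend only on $a$ and $b$ unless indicated by a subscript. The phrase ``for large $n$'' allows a threshold depending on all fixed parameters.

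\subsection{Two classical inequalities}
By a theorem of Tijdeman~\cite{T}, there is $C=C(a,b)$ such that
\begin{equation}\label{e.tij}
q'/q\ge1+(\log q)^{-C}\qquad\text{for all large $q<q'$ in $\Sigma$.}
\end{equation}

For a function $f$ on $[0,Y]$ put $\av f=Y^{-1}\int_0^Yf(w)\,dw$ and $\hat f(\xi)=\av{f(w)e(\xi w)}$. Let $(\xi_i)$ be a finite list of real numbers with at most $M$ terms in any closed interval of length $1/Y$. Then
\begin{equation}\label{e.ls}
\sum_i|\hat f(\xi_i)|^2\le2M\av{|f|^2}.
\end{equation}
For $M=1$ this is the dual form of the mean value theorem of Montgomery and Vaughan~\cite{MV}. In general one orders the list and splits it by taking every $M$th term.

\subsection{Valuations and independence}
Since $a$ and $b$ are multiplicatively independent, there is a prime $p$ whose valuation $\nu$ satisfies $\nu(a)/\log a\ne\nu(b)/\log b$. We fix such a prime. For $q=a^ub^v$, the linear map $(u,v)\mapsto(\log q,\nu(q))$ is invertible. Hence, if $q'=a^{u'}b^{v'}$ and $1/2\le q/q'\le2$, then
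\begin{equation}\label{e.val}
|u-u'|+|v-v'|\ll1+|\nu(q)-\nu(q')|.
\end{equation}

Let $0<\eta<1$. We call positive integers $g_1,\dots,g_d$ \emph{$\eta$-independent} if $p^{|\nu(g_i)-\nu(g_j)|}\ge1/\eta$ for $i\ne j$.

\begin{lemma}\label{l.leb}
If $g_1,\dots,g_d$ are $\eta$-independent and $J_1,\dots,J_d$ are arcs of length $\eta'\ge\eta$, then
$|\{x\in\TT:g_jx\in J_j\text{ for all }j\}|\le(2\eta')^d$.
\end{lemma}

\begin{proof}
Order the $g_j$ by increasing valuation. When $x$ runs through a coset of $p^{-\nu(g_2)}\ZZ/\ZZ$, the points $g_jx$ with $j\ge2$ do not move, while $g_1x$ runs uniformly through at least $1/\eta$ equally spaced points. The proportion of these in $J_1$ is at most $\eta'+\eta$. Now use induction on $d$.
\end{proof}

\subsection{A Cantor set construction}
Fix an integer $R\ge3$. A \emph{cell of level $n$} is an interval $[jR^{-n},(j+1)R^{-n})\subset[0,1)$ with $j\in\ZZ$. Its \emph{children} are its $R$ subcells of level $n+1$.

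\begin{definition}
A probability measure $\mu$ on $[0,1)$ is \emph{regular} if $\mu(I')\le\frac2R\mu(I)$ whenever $I'$ is a child of $I$.
\end{definition}

By the mass distribution principle, a set of positive measure for a regular $\mu$ has dimension at least $1-\log2/\log R$. The next lemma is a version of the generalized Cantor sets of~\cite{BV}. Its proof is the strategy for the potential game of~\cite[Appendix C]{FSU}.

\begin{lemma}\label{l.cantor}
Let $0<s<1$ and $R^{1-s}\ge4$. Suppose that every cell $I$ carries a finite list $\cD(I)$ of proper subcells such that
\begin{equation}\label{e.budget}
\sum_{J\in\cD(I)}(|J|/|I|)^s\le\tfrac12 .
\end{equation}
Then some regular measure gives mass zero to all listed cells. If the lists are empty at all levels less than $n_0$, it gives equal mass to the cells of level $n_0$.
\end{lemma}

\begin{proof}
Put
$$
\Phi(I)=\sum_{I'\supsetneq I}\ \sum_{J\in\cD(I'),\,J\subset I}(|J|/|I|)^s,
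$$
and call $I$ safe if $\Phi(I)<1/2$. The cell $[0,1)$ is safe, and no listed cell is safe. If $I$ is safe, the sum of $\Phi$ over its children is at most $R^s(\Phi(I)+1/2)\le R^s$. So at most $2R^s\le R/2$ children are unsafe. Starting from $[0,1)$, divide the mass of each cell equally among its safe children.
\end{proof}

\section{Families of periodic sets}\label{s.4}

\subsection{The decomposition}
Let $c>0$ be small, and let $Q_n=cR^n/n$. We call $\Sigma_n=\Sigma\cap[Q_n,Q_{n+1})$ the $n$th \emph{generation}. When dealing with it we magnify the line by $R^n$, so that the cells of level $n$ become unit intervals. Put
$$
E_n=\big\{R^n(\gamma_q+j)/q\pm\tfrac13:\ q\in\Sigma_n,\ j\in\ZZ\big\}.
$$
A unit interval that meets an interval of length $2/3$ contains one of its endpoints. Thus, if $n$ is large and the cell of level $n$ containing $x$ does not meet $R^{-n}E_n$, then
\begin{equation}\label{e.goal}
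\|qx-\gamma_q\|\ge\frac{q}{3R^n}\ge\frac c{3n}\ge\frac c{3\log q}\qquad\text{for all }q\in\Sigma_n .
\end{equation}
The \emph{density} of a periodic subset of $\RR$ is its mean number of points per unit length.

\begin{proposition}\label{p.fam}
There are $C_1\in\NN$ and $\theta\in[0.9,1)$, depending only on $a$ and $b$, with the following property. Put
$$
K=n^{2C_1+1},\qquad\eta=\frac1{3K},\qquad T=\Big\lceil\frac{2n\log R}{\log n}\Big\rceil .
$$
For all $R\ge3$ and $\lambda\in(0,1)$ there is $c>0$ such that, for large $n$, the set $E_n$ is a union of \emph{families}. Each family has a \emph{color} $\kappa\ge0$, which is an integer of size $O(\log n)$, and there are $O(\log R)$ families of each color. A family of color $\kappa$ consists of at most $T$ sets $X_j\subset\RR$, with associated integers $g_j\in\Sigma$, such that:
\begin{enumerate}
\item the $g_j$ are $\eta$-independent, and $\omega_j:=g_jR^{-n}\in[n^{-C_1},1]$;
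\item $X_j$ has period $1/\omega_j$ and density at most $\lambda\theta^\kappa/T$;
\item distinct points of $X_j$ are more than $n^{1/4}$ apart.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that $cR\le1$. Fix the sign in the definition of $E_n$, and restrict $q\in\Sigma_n$ to one dyadic range. There are $O(\log R)$ such choices. Each $q$ now contributes an arithmetic progression of density $qR^{-n}\le cR/n$. By~\eqref{e.val}, each value of $\nu(q)$ occurs $O(1)$ times.

Let $\ell=\lceil\log n\rceil$. The $j$th \emph{block} consists of those $q$ with $j\ell\le\nu(q)<(j+1)\ell$. There are at most $T$ non-empty blocks, each with $O(\ell)$ elements. Let $g_j=a^{\min u}b^{\min v}$, the minima being taken over the elements $a^ub^v$ of the block. By~\eqref{e.val} we have $q/g_j\le n^{O(1)}$ on the block, and $\nu(g_j)=j\ell+O(\ell)$. The first bound determines $C_1$. By the second, the $g_j$ are $\eta$-independent once $j$ is restricted to a residue class modulo a suitable constant.

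Next we color the points contributed by one block, counting coincident points that come from different $q$ as different. Call two points neighbors if their distance is at most $n^{1/4}$. A point has no neighbor in its own progression and at most one in any other. Go through the $q$ in increasing order, and give each point the least color $\kappa\ge0$ not used by its previously colored neighbors. This coloring has period $1/\omega_j$, and each color class satisfies (3).

A point of color $\kappa$ coming from $q$ has neighbors coming from at least $\kappa$ different $q'$. If $\kappa\ge1$, one of these has $|\nu(q')-\nu(q)|\ge\kappa/C-1$, where $C=C(a,b)$. As $x$ runs through a progression of difference $1/q$, the point $q'x\in\TT$ runs uniformly through
$$
q/\gcd(q,q')\ge2^{|\nu(q')-\nu(q)|-1}
$$
equally spaced points. Therefore the proportion of the points of $q$ that have a neighbor from $q'$ is at most $2n^{-3/4}+2^{1-|\nu(q')-\nu(q)|}$. Summing over $q'$, the proportion of color $\kappa$ is $O(2^{-\kappa/C}+n^{-1/2})$. Since $\kappa=O(\log n)$, this is $O(\theta^\kappa)$ for a suitable $\theta\in[0.9,1)$.

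Let $X_j$ be the set of points of color $\kappa$ in the $j$th block. Its density is $O(\theta^\kappa\ell cR/n)=O(\theta^\kappa cR\log R/T)$, which gives (2) for small $c$. A family is specified by the sign, the dyadic range, the residue class of $j$ and the color.
\end{proof}

\subsection{A large sieve inequality}
From now on
$$
\sigma=\frac1{1000(C_1+1)} .
$$
For large $n$ we have $n^{1-\sigma}\le T\le n$. The next proof applies the divisor bound to product sets, in the manner of~\cite{BKS}.

\begin{lemma}\label{l.sieve}
There is $C_2>C_1$, depending only on $a$ and $b$, such that for large $n$, every $Y\ge n^{C_2}$, every family and every $f\in L^2[0,Y]$,
$$
\sum_j\sum_{0<|k|\le K}|\hat f(k\omega_j)|^2\le2n^\sigma\av{|f|^2}.
$$
\end{lemma}

\begin{proof}
Suppose that $k\omega_j$ lies in a given interval of length $1/Y$ for $M$ pairs $(k,j)$. By~\eqref{e.ls} it suffices to show that $M\le n^\sigma$. The ratio of any two of these numbers is $1+O(n^{C_1-C_2})$. If $C_2$ is large, \eqref{e.tij} therefore shows that different pairs have different $k$.

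Let $h=\lceil3/\sigma\rceil$ and consider $h$-tuples of such pairs. If two tuples have the same product $g_{j_1}\cdots g_{j_h}$, then their products $k_1\cdots k_h$ are integers of absolute value at most $K^h$ with ratio $1+O(n^{C_1-C_2})$. For $C_2$ large they are equal. The product $g_{j_1}\cdots g_{j_h}$ lies in $\Sigma\cap[1,R^{hn}]$, so it takes $O_R(n^2)$ values. A non-zero integer of absolute value at most $K^h$ has $n^{o(1)}$ factorizations into $h$ factors. Hence $M^h\le n^3$.
\end{proof}

\subsection{Choice of constants}
Fix $s\in[1/2,1)$ with $(1-s)C_2\le\sigma/4$. Let $R$ be any integer that is sufficiently large in terms of $a$ and $b$. In particular, $R^\sigma\ge2$ and $R^{1-s}\ge4$. Put
$$
\lambda=e^{-14}R^{-16},
$$
and take $c$ from Proposition~\ref{p.fam}. Let $Y=Y_n$ be the least power of $R$ with $Y\ge n^{C_2}$. A \emph{window} of generation $n$ is a cell $W$ of length $YR^{-n}$. Its left endpoint is denoted by $x_W$.

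\section{Regular measures of Bohr sets}\label{s.5}

The following proposition extends Lemma~\ref{l.leb} to all regular measures. It is essential that the loss for each $g_j$ is a power of $n$ with exponent less than one.

\begin{proposition}\label{p.bohr}
Let $n$ be large and $n^{1-2\sigma}\le d\le n$. Let $g_1,\dots,g_d\le R^n$ be $\eta$-independent, and let $J_1,\dots,J_d$ be arcs of length $\eta$. Let $\Omega$ be the union of the windows $W$ of generation $n$ such that $g_jx_W\in J_j$ for all $j$. Then every regular measure $\mu$ satisfies
$$
\mu(\Omega)\le(\eta\,n^{0.7})^d .
$$
\end{proposition}

\begin{proof}
Let $B$ be the set of left endpoints of these windows, and let $V$ be the set of positive differences of elements of $B$. Then
\begin{equation}\label{e.V}
\|g_jv\|\le\eta\qquad\text{for all $v\in V$ and all $j$.}
\end{equation}
We show that $V$ misses many ranges of scales. In each such range $B$ cannot branch, and so it loses mass.

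Put $M=n^{2\sigma}$, $U=n^{1/10}$ and $\ell_0=1$. As long as $\ell_i\ge UYR^{-n}$, define $\ell_{i+1}$ as follows. If $V$ meets $[\ell_i/U,\ell_i/M]$, let $\ell_{i+1}$ be a point of the intersection and call $i$ \emph{free}. Otherwise let $\ell_{i+1}=\ell_i/U$ and call $i$ a \emph{gap}. The process stops at some $\ell_t\in[YR^{-n},UYR^{-n})$, and we add the term $\ell_{t+1}=\eta R^{-n}$. All ratios $\ell_i/\ell_{i+1}$ are at least $M$, so $t+1\le n$ for large $n$. Let $f$ be the number of gaps.

\emph{Step 1: there are many gaps.}
Take independent random variables $k_0,\dots,k_t,Z'$, with $k_i$ uniform on $\{0,\dots,\lfloor\ell_i/\ell_{i+1}\rfloor-1\}$ and $Z'$ uniform on $[0,\ell_{t+1})$. Let
$$
Z=\sum_{i=0}^tk_i\ell_{i+1}+Z',\qquad Z_0=\sum_{i\text{ free}}k_i\ell_{i+1}+Z'.
$$
Adding $k_i\ell_{i+1}$ to an independent uniform variable on $[0,\ell_{i+1})$ gives a uniform variable on a subinterval of $[0,\ell_i)$ of relative length at least $1-1/M$. By downward induction on $i$, the variable $Z$ takes values in $[0,1)$ and has density at most
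$$
(1-1/M)^{-n}\le e^{2n/M}\le e^{2d}.
$$

By~\eqref{e.V}, the number $g_j(Z_0-Z')$ is congruent modulo one to a sum of at most $n$ independent variables, each confined to an interval of length $U\eta$. By Hoeffding's inequality this sum is within $U\eta\sqrt n\log n$ of its mean, except with probability at most $2\exp(-2\log^2n)$. Moreover $0\le g_jZ'\le\eta$. So there are arcs $J_j'$ of length $3U\eta\sqrt n\log n$ such that, with probability at least $1/2$, we have $g_jZ_0\in J_j'$ for all $j$.

The difference $Z-Z_0$ takes at most $U^{f+1}Y/\eta$ values. Thus, with probability at least $1/2$, the variable $Z$ lies in a fixed union of that many translates of the set $\{x:g_jx\in J_j'\text{ for all }j\}$. Lemma~\ref{l.leb} gives
$$
\tfrac12\le e^{2d}\,U^{f+1}Y\eta^{-1}\big(6U\eta\sqrt n\log n\big)^d .
$$
Since $UY/\eta\le n^{O(1)}$, it follows that for large $n$
\begin{equation}\label{e.gaps}
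U^{-f}\le(\eta\,n^{0.6+\sigma})^d .
\end{equation}

\emph{Step 2: each gap costs mass.}
For a gap $i$, let $m_i$ be the least integer with $R^{-m_i}\le\ell_i/M$, and let $m_i'$ be the largest integer with $R^{-m_i'}\ge\ell_i/U$. Then $R^{m_i'-m_i}\ge U/(MR^2)$. The ranges $[m_i,m_i']$ for different gaps are disjoint, and none of them goes beyond the level of the windows.

Two points of $B$ in one cell of level $m_i$ differ by less than $\ell_i/M$, and hence by less than $\ell_i/U$. So such a cell has at most two subcells of level $m_i'$ that meet $B$. By regularity, and since $2/R\le R^{-(1-\sigma)}$ and $M=U^{20\sigma}$, these carry at most the proportion
$$
2(MR^2/U)^{1-\sigma}\le U^{-(1-25\sigma)}
$$
of its mass. Multiplying over the gaps and using~\eqref{e.gaps}, we get
$$
\mu(\Omega)\le(\eta\,n^{0.6+\sigma})^{(1-25\sigma)d}.
$$
Finally $\eta^{-25\sigma}\le n^{25\sigma(2C_1+2)}=n^{0.05}$, which completes the proof.
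\end{proof}

\section{The selection argument}\label{s.6}

In the first two subsections we fix a large $n$, a family $(X_j,g_j)$ of color $\kappa$, and an integer $r\ge\kappa$, called the \emph{rank}. We put
$$
\delta=\lambda\theta^\kappa/T,\qquad\lambda_r=\lambda\theta^r,
$$
and assume that $\lambda_r>n^{-\sigma}$.

\subsection{Clusters and patterns}
We use a hierarchy of clusters of the kind introduced by G\'acs~\cite{G}. Let
$$
h_r=\Big\lfloor\frac r{10}\log_R\frac1\theta\Big\rfloor,\qquad H_0=0,\qquad H_t=H_{t-1}+h_r+t+1\quad(t\ge1).
$$
Note that $H_t$ depends on $r$ but not on $n$.

\begin{definition}
Let $X\subset\RR$. A \emph{cluster of order $0$} is an interval $[j,j+1)$, $j\in\ZZ$, that meets $X$. For $t\ge1$, a \emph{cluster of order $t$} is an interval $[jR^{H_t},(j+1)R^{H_t})$, $j\in\ZZ$, that contains at least two clusters of order $t-1$.
\end{definition}

Define collections of \emph{patterns} by $\cP_0=\{\{0\}\}$ and
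$$
\cP_t=\big\{(iR^{H_{t-1}}+P)\cup(i'R^{H_{t-1}}+P'):\ 0\le i<i'<R^{h_r+t+1},\ P,P'\in\cP_{t-1}\big\}.
$$
A pattern in $\cP_t$ consists of $2^t$ integers in $[0,R^{H_t})$. If a cluster of order $t$ has left endpoint $w_0$, then for some $P\in\cP_t$ all the intervals $[w_0+u,w_0+u+1)$, $u\in P$, meet $X$. From $\#\cP_t\le(R^{h_r+t+1}\#\cP_{t-1})^2$ and the definition of $H_t$ we get
$$
\#\cP_t\le R^{2^t(2h_r+6)},\qquad H_t\le2^t(h_r+2).
$$

Let $\tau\ge1$ be the least integer such that $m=2^\tau$ satisfies $\lambda_r^m\le n^{-\sigma}$. We call $\tau$ the \emph{top order}, and write $\cP=\cP_\tau$ and $H=H_\tau$. By minimality, $\lambda_r^{-m}\le n^{2\sigma}$. The choice of $\lambda$ and $h_r$ gives $e^7R^{3h_r+8}\le\lambda_r^{-1/2}$, and so
\begin{equation}\label{e.pat}
\#\cP\cdot R^H\le n^\sigma,\qquad\#\cP\cdot R^H(e^7\lambda_r)^m\le\lambda_r^{m/2}\le n^{-\sigma/2}.
\end{equation}

\subsection{The selection rule}
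Let $G=\eta\ZZ/\ZZ$, a group with $3K$ elements. For a window $W$, let $z_j(W)\in G$ be determined by $g_jx_W\in z_j(W)+[0,\eta)$. Let $\chi$ be the continuous function that equals $1$ on $[-2,2]$, vanishes outside $[-3,3]$, and is linear in between. For $P\in\cP$ and $z\in G$ put
$$
\varphi_{j,P,z}(w)=\sum_{y\in X_j}\sum_{u\in P}\chi(w+u+z/\omega_j-y).
$$
This is well defined because $X_j$ has period $1/\omega_j$. Since $\eta/\omega_j\le1$, we have the following property.
\begin{equation}\label{e.detect}
\begin{gathered}
\text{If $X_j-R^nx_W$ meets $[w_0+u,w_0+u+1)$ for some $u\in P$,}\\
\text{then $\varphi_{j,P,z_j(W)}\ge1$ on $[w_0,w_0+1)$.}
\end{gathered}
\end{equation}

Let $D$ be a set of indices of the family and let $z\in G^D$. We go through $D$ in increasing order and accept or reject each index. When $j$ is reached, let $N_{j,P}(w)$ be the number of previously accepted $i$ with $\varphi_{i,P,z_i}(w)\ge1$, and put
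$$
\pi_{j,P}(w)=\lambda_r^{-\min(N_{j,P}(w),\,m)}\in[1,n^{2\sigma}],\qquad w\in[0,Y].
$$
We \emph{accept} $j$ if
\begin{equation}\label{e.accept}
\av{\pi_{j,P}\,\varphi_{j,P,z_j}}\le7m\delta\av{\pi_{j,P}}\qquad\text{for all }P\in\cP,
\end{equation}
and reject it otherwise. The accepted sets always form few clusters of top order.

\begin{lemma}\label{l.few}
Let $W$ be a window and suppose that $\delta\,\#D\le\lambda_r$. Apply the rule with $z_j=z_j(W)$, and let $X$ be the union of the sets $X_j-R^nx_W$ over the accepted $j$. Then the clusters of top order in $[0,Y)$ have total length at most $Yn^{-\sigma/2}$.
\end{lemma}

\begin{proof}
Let $N_P$ and $\pi_P$ be the functions obtained at the end of the process. Accepting $j$ increases $\pi_{j,P}$ by at most $\lambda_r^{-1}\pi_{j,P}\varphi_{j,P,z_j}$. By~\eqref{e.accept},
$$
\av{\pi_P}\le(1+7m\delta/\lambda_r)^{\#D}\le e^{7m}.
$$
So the set $\{w\in[0,Y]:N_P(w)\ge m\}$ has measure at most $Y(e^7\lambda_r)^m$.

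Consider a cluster of top order with left endpoint $w_0$ and a corresponding pattern $P$. The pattern gives $m$ distinct points of $X$ within distance $R^H\le n^{1/4}$ of each other. By Proposition~\ref{p.fam}(3) they belong to $m$ different sets $X_j-R^nx_W$. By~\eqref{e.detect}, $N_P\ge m$ on $[w_0,w_0+1)$. Hence there are at most $\#\cP\cdot Y(e^7\lambda_r)^m$ such clusters, and~\eqref{e.pat} finishes the proof.
\end{proof}

We say that $z\in G^D$ is \emph{obstructed} if at least $0.9\,\#D$ indices are rejected.

\begin{lemma}\label{l.obs}
If $d=\#D\ge n^{1-2\sigma}$, then the proportion of obstructed vectors in $G^D$ is at most $n^{-0.8d}$.
\end{lemma}

\begin{proof}
Relabel $D$ as $\{1,\dots,d\}$ and choose $z$ uniformly at random. The function $\pi_{j,P}$ depends only on $z_1,\dots,z_{j-1}$. Let $\varepsilon_j$ be the conditional probability, given these, that $j$ is rejected. We claim that for every outcome
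\begin{equation}\label{e.eps}
\sum_{j=1}^d\varepsilon_j\le n^{7\sigma}.
\end{equation}

We have a Fourier expansion $\varphi_{j,P,z}(w)=\sum_kc_k\,e(k\omega_jw+kz)$, in which
$$
c_0\le5m\delta,\qquad|c_k|\ll m\delta\min\big(1,(k\omega_j)^{-2}\big).
$$
Since $K\omega_j^2\ge n$, we have $\sum_{|k|>K}|c_k|\le m\delta$ for large $n$. Thus, if~\eqref{e.accept} fails for $P$, then
$$
\Big|\sum_{0<|k|\le K}c_k\,\hat\pi_{j,P}(k\omega_j)\,e(kz_j)\Big|\ge m\delta\av{\pi_{j,P}}\ge m\delta .
$$
The characters $e(kz)$, $|k|\le K$, are orthonormal on $G$. Chebyshev's inequality gives
$$
\varepsilon_j\ll\sum_{P\in\cP}\ \sum_{0<|k|\le K}|\hat\pi_{j,P}(k\omega_j)|^2 .
$$

Because $\pi_{j,P}$ varies with $j$, we combine Lemma~\ref{l.sieve} with the Rademacher--Menshov decomposition. For a dyadic interval of integers $I\subset\{1,\dots,d-1\}$, let $\Delta_I=\pi_{\max I+1,P}-\pi_{\min I,P}\ge0$. Each $\pi_{j,P}$ is the sum of the constant $1$ and $O(\log n)$ of the functions $\Delta_I$. The $\Delta_I$ with $I$ of a given length add up to at most $n^{2\sigma}$, so $\sum_I\Delta_I^2\ll n^{4\sigma}\log n$ pointwise. By the Cauchy--Schwarz inequality and Lemma~\ref{l.sieve},
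$$
\sum_j\sum_{0<|k|\le K}|\hat\pi_{j,P}(k\omega_j)|^2\ll n^\sigma\log n\,\Big(1+\sum_I\av{\Delta_I^2}\Big)\ll n^{5\sigma}\log^2n .
$$
As $\#\cP\le n^\sigma$, this proves~\eqref{e.eps}.

Let $\xi_j$ be the indicator of the event that $j$ is rejected, and put $u=n^{1-9\sigma}$. The product $\prod_j(1+u\xi_j)/(1+u\varepsilon_j)$ has expectation one. By~\eqref{e.eps} its denominator is at most $\exp(n^{1-2\sigma})\le e^d$. Therefore $z$ is obstructed with probability at most $e^du^{-0.9d}\le n^{-0.8d}$.
\end{proof}

\subsection{Proof of Theorem~\ref{m.A}}
Call a window $W$ of generation $n$ \emph{exceptional} if $(z_j(W))_{j\in D}$ is obstructed for some family, some rank $r$ with $\lambda_r>n^{-\sigma}$, and some set $D$ of at least $n^{1-2\sigma}$ indices of the family. This definition does not involve any measure.

\begin{lemma}\label{l.exc}
For large $n$, every regular measure gives mass at most $n^{-2}$ to the union of the exceptional windows of generation $n$.
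\end{lemma}

\begin{proof}
There are $O_R(\log^2n)$ choices of the family and the rank. For $d\ge n^{1-2\sigma}$ there are at most $(eT/d)^d\le(en^{2\sigma})^d$ sets $D$ of size $d$. By Lemma~\ref{l.obs}, each has at most $\eta^{-d}n^{-0.8d}$ obstructed vectors. By Proposition~\ref{p.bohr}, the windows giving any one vector have mass at most $(\eta n^{0.7})^d$. So the total mass is at most
$$
O_R(\log^2n)\sum_{d\ge n^{1-2\sigma}}(e\,n^{2\sigma-0.1})^d\le n^{-2}.\qedhere
$$
\end{proof}

We now construct the lists for Lemma~\ref{l.cantor}. Fix a large $n_1$. We do the following for every $n\ge n_1$, every non-exceptional window $W$ of generation $n$, and every family of that generation. We identify $W$ with $[0,Y)$ by the map $x\mapsto R^n(x-x_W)$.

Let $\kappa$ be the color of the family and $D_0$ its set of indices. As long as $\#D_i\ge n^{1-2\sigma}$ and $\lambda_{\kappa+i}>n^{-\sigma}$, apply the selection rule to $D_i$ with rank $r=\kappa+i$ and $z_j=z_j(W)$, and let $D_{i+1}$ be the set of rejected indices. Since $W$ is not exceptional and $\theta\ge0.9$, we have $\#D_i\le\theta^iT$. Hence $\delta\,\#D_i\le\lambda_{\kappa+i}$, and Lemma~\ref{l.few} applies in every round. There are $O(\log n)$ rounds. The sets $X_j$ left at the end have total density at most $n^{-\sigma}$, whichever of the two conditions stopped the process. Their periods are at most $Y$, so together they have at most $2Yn^{-\sigma}$ points in the window.

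We make two kinds of entries.
\begin{enumerate}
\item In each round, consider the clusters formed by the sets accepted in that round. If $1\le t\le\tau$ and a cell of magnified length $R^{H_t}$ contains exactly one cluster of order $t-1$, put that cluster on the list of the cell.
\item Put on the list of $W$ all cells of level $n$ that lie in a cluster of top order in some round, and all those that meet one of the sets left at the end.
\end{enumerate}
A cluster of order less than $\tau$ is either listed or contained in a cluster of the next order. So every cell of level $n$ in $W$ that meets $R^{-n}E_n$ is contained in a listed cell.

We check~\eqref{e.budget} for a cell $I$. For entries of the first kind, the pair $(r,t)$ and the level of $I$ determine the generation, and then $I$ determines the window. Only the $O((r+1)\log R)$ families of color at most $r$ can have a round of rank $r$. Each of them contributes at most one cell, of relative length $R^{-(h_r+t+1)}\le\theta^{r/10}R^{-t}$. As $s\ge1/2$, these entries contribute
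$$
\ll\log R\sum_{r\ge0}\sum_{t\ge1}(r+1)\theta^{r/20}R^{-t/2}\ll R^{-1/2}\log R,
$$
which is at most $1/4$ for large $R$. For entries of the second kind, note that $I$ is a window for at most two generations $n\ge n_1$. By Lemma~\ref{l.few} and the choice of $s$, each of these contributes
$$
O_R(\log^2n)\cdot Yn^{-\sigma/2}\cdot Y^{-s}=O_R(n^{-\sigma/4}\log^2n),
$$
which is at most $1/8$ if $n_1$ is large.

Lemma~\ref{l.cantor} now gives a regular measure $\mu$ that vanishes on all listed cells. By Lemma~\ref{l.exc} and the Borel--Cantelli lemma, $\mu$-almost every $x$ lies in a non-exceptional window of generation $n$ for all large $n$. So almost every $x$ satisfies~\eqref{e.goal} for all large $n$, and $\mu(\Bad(\log,\gamma))=1$. If $n_1$ is large enough, then $\mu$ gives positive mass to the interval in the statement of the theorem. The part of $\Bad(\log,\gamma)$ in that interval therefore has dimension at least $1-\log2/\log R$. Letting $R\to\infty$ proves Theorem~\ref{m.A}.\qed

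\section{Larger targets: an entropy argument}\label{s.7}

In this section $a$ and $b$ are coprime, and the notation of Sections~\ref{s.4}--\ref{s.6} is no longer in force. Step 4 below averages Fourier coefficients over powers of $b$ modulo a power of $a$. This idea is due to Host~\cite{H}, and it is also used in~\cite{BLMV}.

\subsection{Proof of Theorem~\ref{m.B}}
Fix $\beta<\beta_1<\beta_2<1/4$, a number $\varepsilon>0$ with $(1+2\varepsilon)\beta_2<1/4$, and an integer $L\ge2$ with $\beta_1(1-1/L)>\beta$. Implied constants may depend on these numbers, but not on $C$. We fix $C\ge4$ and let $N\to\infty$.

Put $t=\log N$, $\psi=C/t$ and $K=t^{1+2\varepsilon}$. We may assume that all the arcs have length $\psi$. Let $A$ and $B$ be the least powers of $a$ and $b$ that exceed $2K^2$, and let
$$
n=\Big\lfloor\frac t{L\log\max(A,B)}\Big\rfloor\asymp\frac t{\log t}.
$$
Let $S$ be the set in the theorem, and suppose that $|S|>N^{-\beta}$. Let $\PP$ be the probability measure with density $f=1_S/|S|$, and let $\EE$ denote expectation with respect to $\PP$.

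Let $\cF_{i,j}$ be the $\sigma$-algebra generated by $x\mapsto A^iB^jx$. For a function $h$, write $h_{i,j}$ for its conditional expectation on $\cF_{i,j}$ with respect to \emph{Lebesgue} measure. By the Chinese remainder theorem, $\cF_{i,j+1}$ and $\cF_{i+1,j}$ are conditionally independent given $\cF_{i+1,j+1}$ under Lebesgue measure.

\emph{Step 1: choice of a square.}
Consider the points $(i,j)=(un,vn)$ with integers $u,v\ge0$ and $u+v\le L-2$. Call such a point good for $x$ if both $f_{i,j}(x)/f_{i+n,j}(x)$ and $f_{i,j}(x)/f_{i,j+n}(x)$ are at most $N^{\beta_1/L}$. If no point is good for $x$, then a path of $L-1$ steps from the origin reaches one of $L$ possible points, at which
$$
f_{i,j}(x)\le N^{\beta-\beta_1(1-1/L)}=o(1).
$$
Since $\PP(f_{i,j}\le y)\le y$, this has probability $o(1)$. So some fixed point $(i_0,j_0)$ is good with probability at least $L^{-2}$. From now on $i_0\le i<i_0+n$ and $j_0\le j<j_0+n$. Note that $A^{i+1}B^{j+1}\le N$.

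Let $r_i=f_{i,j_0}/f_{i+1,j_0}$ and define the events
$$
E_i=\{r_i\le A^{\beta_2}\},\qquad E_j'=\{f_{i_0,j}/f_{i_0,j+1}\le B^{\beta_2}\}.
$$
If $(i_0,j_0)$ is good for $x$, then $\sum_i\log r_i\le(\beta_1+o(1))\,n\log A$. Also $\PP(r_i\le y)\le y$, so the negative parts of the $\log r_i$ have expectation at most one. With probability $1-o(1)$ their sum is $o(n\log A)$. When both things happen, $E_i$ holds for at least $(1-\beta_1/\beta_2-o(1))n$ values of $i$. The same applies to the $E_j'$. Hence
\begin{equation}\label{e.square}
\sum_{i,j}\PP(E_i\cap E_j')^2\ge n^{-2}\Big(\sum_{i,j}\PP(E_i\cap E_j')\Big)^2\gg n^2 .
\end{equation}

\emph{Step 2: mutual information.}
Let $Q_{i,j}$ be the probability measure with density $f_{i,j+1}f_{i+1,j}/f_{i+1,j+1}$, where $0/0=0$. Let
$$
F_{i,j}=\{y\in\TT:\ qy\in I_{qA^iB^j}\text{ for some }q\in\Sigma,\ q\le t^\varepsilon\}.
$$
Then $f_{i,j}(x)=0$ whenever $A^iB^jx\in F_{i,j}$. Put $H_{i,j}=\int f_{i,j}\log f_{i,j}\in[0,\beta t]$. The relative entropy of $f_{i,j}\,dx$ with respect to $Q_{i,j}$ is the left-hand side below, and Jensen's inequality gives
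$$
H_{i,j}-H_{i+1,j}-H_{i,j+1}+H_{i+1,j+1}\ge-\log Q_{i,j}(f_{i,j}>0)\ge Q_{i,j}(A^iB^jx\in F_{i,j}).
$$
The sum over the square telescopes, so
\begin{equation}\label{e.info}
\sum_{i,j}Q_{i,j}(A^iB^jx\in F_{i,j})\le2\beta t .
\end{equation}

\emph{Step 3: a test function.}
Define $F_{i,j}'$ like $F_{i,j}$, using the middle halves of the arcs. It is a union of $\asymp\log^2t$ sets of measure $\psi/2$, one for each $q$. As in Lemma~\ref{l.leb}, the sets for $q$ and $q'$ intersect in measure at most
$$
\psi\Big(\psi+\frac{\gcd(q,q')}{\max(q,q')}\Big).
$$
The sum of this over $q'\in\Sigma\cap[1,t^\varepsilon]$ is $O(\psi)$. The Cauchy--Schwarz inequality now gives $|F_{i,j}'|\gg\psi\log^2t$.

Let $\Phi$ be the convolution of $1_{F_{i,j}'}$ with a fixed smooth probability density rescaled to have support in $(-t^{-1-\varepsilon},t^{-1-\varepsilon})$. Then $0\le\Phi\le1_{F_{i,j}}$, and $\Phi(y)=\sum_kc_ke(ky)$ with
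\begin{equation}\label{e.coef}
c_0=|F_{i,j}'|\gg\psi\log^2t,\qquad|c_k|\le c_0,\qquad\sum_{|k|>K}|c_k|=o(c_0).
\end{equation}

Write each integer $k$ as $k=k'B+k''A$, with $k'=k''=0$ for $k=0$, and put
\begin{align*}
U_{i,j}(k)&=\EE\big[1_{E_i}\,e(k'A^iB^{j+1}x)\mid\cF_{i+1,j+1}\big],\\
V_{i,j}(k)&=\EE\big[1_{E_j'}\,e(k''A^{i+1}B^jx)\mid\cF_{i+1,j+1}\big].
\end{align*}
The measure with density $(f1_{E_i})_{i,j+1}(f1_{E_j'})_{i+1,j}/f_{i+1,j+1}$ is dominated by $Q_{i,j}$. By conditional independence, the integral of $e(kA^iB^jx)$ against it equals $\EE[U_{i,j}(k)V_{i,j}(k)]$. For $k=0$ this is at least
$$
\EE\big[\PP(E_i\cap E_j'\mid\cF_{i+1,j+1})^2\big]\ge\PP(E_i\cap E_j')^2 .
$$
Integrating $\Phi(A^iB^jx)$ and using~\eqref{e.coef}, we obtain
\begin{equation}\label{e.lower}
\begin{split}
\frac{Q_{i,j}(A^iB^jx\in F_{i,j})}{|F_{i,j}'|}\ge{}&\PP(E_i\cap E_j')^2-o(1)\\
&-\sum_{0<|k|\le K}\big(\EE|U_{i,j}(k)|^2+\EE|V_{i,j}(k)|^2\big).
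\end{split}
\end{equation}

\emph{Step 4: the non-zero frequencies.}
The quantity
$$
w_i(\zeta)=\EE\,\Big|\EE\big[1_{E_i}\,e(\zeta A^iB^{j_0}x)\mid\cF_{i+1,j_0}\big]\Big|^2
$$
depends only on the class of $\zeta$ modulo $A$. Given $\cF_{i+1,j_0}$, the point $A^iB^{j_0}x$ takes $A$ equally spaced values, with conditional probabilities $r_i/A$, and it determines whether $E_i$ holds. So Parseval's identity gives $\sum_{\zeta\bmod A}w_i(\zeta)\le A^{\beta_2}$. Since $\cF_{i+1,j+1}\subset\cF_{i+1,j_0}$ and $k'B\equiv k\pmod A$, Jensen's inequality gives
$$
\EE|U_{i,j}(k)|^2\le w_i(kB^{j-j_0}).
$$

We claim that each congruence $kB^{j-j_0}\equiv\zeta\pmod A$ has at most $t^{1/2+o(1)}$ solutions $(k,j)$ with $0<|k|\le K$. All solutions have the same $d=\gcd(k,A)\le K$. For two solutions, the integer $k_1k_2/d^2$ has absolute value less than $A/(2d)$, and its class modulo $A/d$ is determined by $j_1+j_2$. So $k_1k_2$ takes at most $2n$ values. By the divisor bound, $k$ takes at most $t^{1/2+o(1)}$ values.

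Moreover $k$ determines $j$. Indeed, the lifting-the-exponent lemma shows that the order of $b$ modulo a divisor $D$ of a power of $a$ is $\gg D$. Hence the order of $B$ modulo $A/d$ is $\gg K/\log t$, which exceeds $n$. This proves the claim.

It follows that
$$
\sum_{i,j}\sum_{0<|k|\le K}\EE|U_{i,j}(k)|^2\le nA^{\beta_2}t^{1/2+o(1)}=o(n^2),
$$
because $2(1+2\varepsilon)\beta_2<1/2$. By symmetry the same holds for $V_{i,j}$.

\emph{Conclusion.} Sum~\eqref{e.lower} over the square, and use~\eqref{e.square} and~\eqref{e.coef}. This gives
$$
\sum_{i,j}Q_{i,j}(A^iB^jx\in F_{i,j})\gg n^2\psi\log^2t\gg Ct .
$$
For large $C$ this contradicts~\eqref{e.info}, and Theorem~\ref{m.B} is proved.\qed

\subsection{Proof of Corollaries~\ref{m.C} and~\ref{m.D}}
We first restate Theorem~\ref{m.B} for finite sets. Let $\rho>3/4$, choose $\beta\in(0,1/4)$ with $\beta>1-\rho$, and let $\psi=C/\log N$ with $C$ from Theorem~\ref{m.B}. Suppose that $X$ is $1/N$-separated, and that for each $q\in\Sigma\cap[1,N]$ the set $qX$ misses an arc of length $3\psi$. The intervals of length $\psi/N$ centered at the points of $X$ are disjoint, and their images under $q$ miss the middle third of that arc. So for large $N$
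\begin{equation}\label{e.count}
\#X\le N^{1-\beta}/\psi<N^\rho .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{m.C}]
Part (1) follows from Theorem~\ref{m.A}. For part (2), note that $\Bad(g,\gamma)$ is the union over $k\in\NN$ of the sets
$$
S_k=\{x:\ g(q)\|qx-\gamma_q\|\ge1/k\text{ for all }q\in\Sigma,\ q\ge a^k\}.
$$
Suppose that $S_k$ is not empty. For $q\in\Sigma\cap[1,N]$, the set $q(a^kS_k)$ misses an arc of length $1/(k\,g(a^kN))$. As $g$ is monotone, $\liminf_Ng(a^kN)/\log N=0$. So for every $\rho>3/4$ and infinitely many $N$, the bound~\eqref{e.count} applies to all $1/N$-separated subsets of $a^kS_k$. Thus $a^kS_k$ has lower box dimension at most $3/4$, and $\dim S_k=\dim(a^kS_k)\le3/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{m.D}]
Part (1) follows from~\eqref{e.count}. For part (2), observe that $\Bad(\log,0)$ is the union over $k\in\NN$ of the sets
$$
\{x:\ \|qx\|\ge1/(k\log2q)\text{ for all }q\in\Sigma\}.
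$$
By Theorem~\ref{m.A}, one of them has Hausdorff dimension, and hence lower box dimension, greater than $\rho$. For every large $N$ it contains a $1/N$-separated set with at least $N^\rho$ points, and this set has the required property.
\end{proof}

\section{Examples}\label{s.8}

\subsection{Furstenberg's sequence}
Let $s_1<s_2<\cdots$ be the integers $2^u3^v$, so that $\log s_n\asymp\sqrt n$ for $n\ge2$. In this notation the bound recorded in~\cite{M12} is $\inf_{n\ge2}\sqrt n\,\log n\,\|s_nx-\gamma_n\|>0$. By Theorem~\ref{m.A}, after discarding the countably many $x$ for which a term vanishes, the set
$$
\Big\{x:\ \inf_{n\ge1}\sqrt n\,\|s_nx-\gamma_n\|>0\Big\}
$$
has dimension one for every sequence $(\gamma_n)$. If $\sqrt n$ is replaced by any sequence that is $o(\sqrt n)$, then Corollary~\ref{m.C}, applied to its running maximum, shows that the dimension is at most $3/4$.

\subsection{Runs of binary digits}
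Let $x$ be irrational, and let $L_{u,v}(x)$ be the number of consecutive equal binary digits of $3^vx$ starting at place $u+1$ after the point. Then $L_{u,v}(x)=-\log_2\|2^u3^vx\|+O(1)$. By Theorem~\ref{m.A}, the set of $x$ for which
$$
L_{u,v}(x)-\log_2(u+v+1)
$$
is bounded above for all $u,v\ge0$ has dimension one. By Corollary~\ref{m.C}, if this difference is required to stay below a given function of $u+v$ that tends to $-\infty$, however slowly, then the dimension is at most $3/4$.

\begin{thebibliography}{99}

\bibitem{BH} D. Badziahin and S. Harrap, \emph{Cantor-winning sets and their applications}, Adv. Math. \textbf{318} (2017), 627--677.

\bibitem{BV} D. Badziahin and S. Velani, \emph{Multiplicatively badly approximable numbers and generalised Cantor sets}, Adv. Math. \textbf{228} (2011), 2766--2796.

\bibitem{BKS} J. Bourgain, S. Konyagin and I. Shparlinski, \emph{Product sets of rationals, multiplicative translates of subgroups in residue rings, and fixed points of the discrete logarithm}, Int. Math. Res. Not. (2008), rnn090.

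\bibitem{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1705--1722.

\bibitem{FSU} L. Fishman, D. Simmons and M. Urba\'nski, \emph{Diophantine approximation and the geometry of limit sets in Gromov hyperbolic metric spaces}, Mem. Amer. Math. Soc. \textbf{254} (2018), no. 1215.

\bibitem{F} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory \textbf{1} (1967), 1--49.

\bibitem{G} P. G\'acs, \emph{Reliable computation with cellular automata}, J. Comput. System Sci. \textbf{32} (1986), 15--78.

\bibitem{GM} D. Gayfulin and N. Moshchevitin, \emph{On Furstenberg's Diophantine result}, Mosc. J. Comb. Number Theory \textbf{12} (2023), no. 4; arXiv:2301.08212.

\bibitem{H} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995), 419--428.

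\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{M07} N. Moshchevitin, \emph{Density modulo 1 of sublacunary sequences: application of Peres--Schlag's arguments}, arXiv:0709.3419.

\bibitem{M12} N. Moshchevitin, \emph{On some open problems in Diophantine approximation}, arXiv:1202.4539.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Two Erd\H os problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. \textbf{42} (2010), 295--300.

\bibitem{T} R. Tijdeman, \emph{On integers with many small prime factors}, Compositio Math. \textbf{26} (1973), 319--330.

\end{thebibliography}

\end{document}
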